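\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\sech}{sech}

\title[Formation of vacuum]{Finite time formation of vacuum for the one-dimensional non-isentropic compressible Navier--Stokes(--Poisson) equations with temperature-dependent transport coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Cauchy problem for a one-dimensional ideal polytropic gas with viscosity $\tilde\mu\theta^\alpha$ and heat conductivity $\tilde\kappa\theta^\beta$, with or without a self-consistent electric field. For the Navier--Stokes equations, large solutions away from vacuum are known to be global when $\alpha$ is small, while the case of general $\alpha$ has been open. We show that global existence is false in general. For every adiabatic exponent $\gamma>1$ and all large $\alpha$, and for every $\alpha>1$ and all large $\gamma$, we construct smooth solutions whose density and temperature are initially bounded away from zero and vanish at a point in finite time. The result holds for the Chapman--Enskog relation $\beta=\alpha$ if $\tilde\kappa/\tilde\mu$ is small, and for every $\beta>\alpha$ with arbitrary $\tilde\mu,\tilde\kappa>0$. The data are constant outside a compact set and have arbitrarily small relative entropy. The proof combines a topological construction of self-similar solutions with a finite-codimensional stability argument.
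\end{abstract}

\maketitle

\section{Introduction}
\subsection{The models}
In Lagrangian coordinates, a viscous, heat-conducting, ideal polytropic gas on the line obeys
\begin{equation}\label{nsp}
\begin{cases}
v_t=u_x,\\
u_t+\left(\frac{R\theta}{v}\right)_x=\left(\frac{\mu u_x}{v}\right)_x+\varsigma\frac{\Phi_x}{v},\\
C_v\theta_t+\frac{R\theta}{v}u_x=\frac{\mu u_x^2}{v}+\left(\frac{\kappa\theta_x}{v}\right)_x,\\
\left(\frac{\Phi_x}{v}\right)_x=1-ve^{-\chi\Phi}.
\end{cases}
\end{equation}
The unknowns are the specific volume $v$, the velocity $u$, the temperature $\theta$ and the electric potential $\Phi$. We have $R>0$ and $C_v=R/(\gamma-1)$ with $\gamma>1$. For $\varsigma=0$ the last equation is dropped and \eqref{nsp} is the Navier--Stokes system. For $\varsigma=1$ it is the Navier--Stokes--Poisson (NSP) system for electrons ($\chi=0$) or for ions under the Boltzmann relation ($\chi=1$). We require $\Phi_x\in L^2(\R)$, and $\Phi\to0$ at infinity if $\chi=1$.

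We take the transport coefficients
\begin{equation}\label{transport}
\mu=\tilde\mu\theta^\alpha,\qquad \kappa=\tilde\kappa\theta^\beta,\qquad \tilde\mu,\tilde\kappa>0.
\end{equation}
The Chapman--Enskog expansion for inverse power forces gives \eqref{transport} with $\beta=\alpha\ge\frac12$; Maxwellian molecules have $\alpha=1$ and softer forces have $\alpha>1$ \cite{CC}. For constant coefficients, the theorem of Kazhikhov and Shelukhin \cite{KS} says that Navier--Stokes solutions starting away from vacuum are global, whatever their size. Whether this remains true under \eqref{transport} is a long-standing question; see \cite{JK,LYZZ,WZ} and \cite[Remark 1.1]{WZh}. We show that in general it does not.

\subsection{The main results}
Let $\alpha>1$ and put
\[
\delta=\frac1{2\alpha-1}\in(0,1),\qquad \eta=\frac1{\alpha(\gamma-1)},\qquad \ve=\frac{\tilde\kappa}{\alpha\eta^2R\tilde\mu}.
\]
From now on $t,x,u$ are measured in the units $\tilde\mu/R$, $\tilde\mu\sqrt{\eta/R}$, $\sqrt{\eta R}$. Then \eqref{nsp}--\eqref{transport} becomes
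\begin{equation}\label{sys}
\begin{cases}
v_t=u_x,\qquad u_t=\sigma_x+k_1E,\qquad \eta\sigma=(\theta^\alpha u_x-\theta)/v,\\
\alpha\theta_t=\sigma u_x+\alpha\ve\,(\theta^\beta\theta_x/v)_x,\\
E=\Phi_x/v,\qquad E_x=k_2(1-ve^{-\chi\Phi}),
\end{cases}
\end{equation}
with $k_1=\varsigma/(\eta R)$ and $k_2=\tilde\mu^2\eta/R$. The first theorem provides exact singular solutions.

\begin{theorem}\label{thm1}
For each $\gamma>1$ there is $\alpha_0(\gamma)>1$, and for each $\alpha>1$ there is $\gamma_0(\alpha)>1$, with the following property. Assume
\begin{equation}\label{AB}
{\rm(A)}\quad\alpha\ge\alpha_0(\gamma)\qquad\text{or}\qquad{\rm(B)}\quad\gamma\ge\gamma_0(\alpha).
\end{equation}
Then there is $\ve_0=\ve_0(\alpha,\gamma)>0$ such that, for $0\le\ve\le\ve_0$, $\beta=\alpha$ and $\varsigma=0$, the system \eqref{sys} has a smooth solution for $t<T$ of the form
\begin{equation}\label{ss}
(v,u,\theta)=\big(e^{n\tau}V(\xi),\,e^{-\delta\tau}U(\xi),\,e^{-2\delta\tau}\Theta(\xi)\big),\qquad \xi=e^\tau x,\qquad T-t=\frac{e^{-\omega\tau}}{\omega},
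\end{equation}
where $\omega>0$ and $n=1-\delta-\omega>0$. The functions $V,\Theta$ are even and positive, and $U$ is odd. As $\xi\to+\infty$, the functions $\xi^nV$, $\xi^{-\delta}U$ and $\xi^{-2\delta}\Theta$ have positive finite limits, and all their derivatives with respect to $\ln\xi$ stay bounded.
\end{theorem}

These solutions are unbounded at infinity. Our main result is that the same singularity develops from compactly supported perturbations of the equilibrium $(1,0,1)$.

\begin{theorem}\label{thm2}
Let $\varsigma,\chi\in\{0,1\}$. Assume \eqref{AB} and one of the following:
\begin{itemize}
\item $\beta=\alpha$ and $0<\ve\le\ve_0$;
\item $\beta>\alpha$, with $\tilde\mu,\tilde\kappa>0$ arbitrary.
\end{itemize}
Then for every $e_0>0$ there are $T\in(0,\infty)$ and initial data with
\begin{gather}
(v_0-1,u_0,\theta_0-1)\in C_c^\infty(\R),\qquad \inf v_0>0,\qquad\inf\theta_0>0,\qquad\int_\R(v_0-1)\,dx=0,\label{data}\\
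\int_\R\Big[(v_0-\ln v_0-1)+u_0^2+(\theta_0-\ln\theta_0-1)\Big]dx\le e_0,\label{small}
\end{gather}
such that the solution of the Cauchy problem is smooth on $[0,T)\times\R$ and satisfies there
\begin{equation}\label{rates}
v\thicksim r^{-n},\qquad\theta\thicksim r^{2\delta},\qquad|u|\lesssim r^\delta,\qquad\text{where}\quad r\thicksim\min\{|x|,1\}+(T-t)^{1/\omega}.
\end{equation}
Here $\omega,n>0$ are the exponents of Theorem \ref{thm1}, taken for $\ve=0$ if $\beta>\alpha$. In particular, the density $1/v(t,0)$ and the temperature $\theta(t,0)$ tend to zero as $t\to T$.
\end{theorem}

\begin{remark}
No force or boundary acts on the gas when $\varsigma=0$, and the density, velocity and temperature stay bounded from above. In case {\rm(A)} the proof gives $2\delta/\omega\to1$ as $\alpha\to\infty$, so the temperature reaches absolute zero at an almost linear rate.
\end{remark}

\begin{remark}
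The range $\alpha>1$ in {\rm(B)} is optimal among kinetic exponents for singularities of the form \eqref{ss}, because $\omega,n>0$ forces $\delta<1$. We do not compute $\alpha_0,\gamma_0,\ve_0$. We make no claim for $\alpha\le1$, for $\beta<\alpha$, or for the values of $\gamma$ and $\tilde\kappa/\tilde\mu$ that the Boltzmann equation assigns to a monatomic gas. Theorem \ref{thm2} shows that a global theory for such a gas with $\alpha>1$ would have to use these values.
\end{remark}

\subsection{Related results and main ideas}
For constant viscosity the large data theory is well developed. Besides \cite{KS}, we mention the non-formation of vacuum by Hoff--Smoller \cite{HS}, the large time behavior by Li--Liang \cite{LL}, and the results for $\kappa=\tilde\kappa\theta^\beta$ in \cite{JK,PZ}. For temperature-dependent viscosity, global smooth solutions were obtained for $\gamma$ close to $1$ by Liu--Yang--Zhao--Zou \cite{LYZZ}, and for $\alpha$ small in terms of the data by Wang--Zhao \cite{WZ} (with an additional factor $h(v)$), Sun--Zhang--Zhao \cite{SZZ} and Wang--Zhang \cite{WZh}. Li--Lu--Shang \cite{LLS} treat $\alpha>2$, $\beta>2\alpha+4$ on an interval at sufficiently high temperature. For the NSP system, after the work \cite{TYZZ}, Zhang and Zhao \cite{ZZ} proved global existence and convergence to equilibrium for constant coefficients, and for coefficients $h(v)\theta^\alpha$ with $|\alpha|$ small. Their paper is our starting point.

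The known singularities are of other kinds. Those in \cite{Xin,CLY} require vacuum in the initial data. The implosions in \cite{MRRS,BCG,CLZ,GH} are three-dimensional and are perturbations of Euler flows. Backward self-similar Navier--Stokes flows were examined in \cite{GIL}. To our knowledge, no singularity was known for \eqref{nsp}--\eqref{transport} from smooth data with positive density and temperature. In our solutions viscosity is of leading order.

The main ideas are as follows.
\begin{enumerate}
\item For small $\eta$ the viscous stress nearly balances the pressure, so $u_x\approx\theta^{1-\alpha}$: colder gas expands faster. If heat conduction is weak, then $(\theta^\alpha)_t\approx\sigma$. Hence $u-(\theta^\alpha)_x$, a thermal analogue of the effective velocity of Kanel$'$ \cite{Ka}, is almost conserved. Setting it to zero gives an explicit cold core, for any rate $\omega$.

\item Far from the core, the stress and the heat flux each have a rapidly growing mode. We remove them by shooting in $\omega$ and in the curvature of $\Theta$ at the origin, using Wa\.zewski's principle \cite{Wa}. The rate is thus selected in the outer region, as in the work of Herrero--Vel\'azquez \cite{HV}. Scale-invariant ratios make the equations autonomous; see \cite{KOT} for this device in shear flows.

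\item To localize the solution we follow the general scheme of \cite{MRRS,BCG}: damping at high order, finitely many unstable modes, and Brouwer's theorem. The change of variables $\sinh y=e^\tau\sinh x$ makes both the profile and the constant state bounded. A single weighted energy estimate then suffices, and no eigenvalue needs to be located.
\end{enumerate}

\subsection{Outline of the paper and notations}
Theorems \ref{thm1} and \ref{thm2} are proved in Sections 2 and 3. The appendix contains a lemma on singular ordinary differential equations.

\textit{Notations.} The letters $c,C$ denote positive constants, whose dependence is specified in each section. We write $f\lesssim g$ for $f\le Cg$, and $f\thicksim g$ if also $g\lesssim f$. The norm of $L^2(\R)$ is $\|\cdot\|$.

\section{The proof of Theorem \ref{thm1}}
The exponent $\omega$ is sought in an interval $I$.
\begin{itemize}
\item In case (A), $\gamma$ is fixed, $\eta\thicksim\delta\to0$, and $I=[2\delta-\delta^{19/10},2\delta+\delta^{19/10}]$. Constants may depend on $\gamma$.
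\item In case (B), $\alpha$ is fixed, $\eta\to0$, and $I=[\omega_1,\omega_2]$, where $\omega_2=\frac12\min\{\delta,1-\delta\}$ and $\omega_1=\omega_1(\alpha)>0$ is small. Constants may depend on $\alpha$ and $\omega_1$.
\end{itemize}
We will choose, in this order, $\omega_1$, a large $\xi_1$, a small $\eta$, a large $\Lambda$ and a small $\ve_0$.

\subsection{The profile equations}
Let $M=\Theta^\alpha$. Since $2\alpha\delta=1+\delta$, the ansatz \eqref{ss} solves \eqref{sys} if
\begin{equation}\label{P}
U'=w,\quad\xi V'=w-nV,\quad\Sigma'=\xi w-\delta U,\quad M'=\frac{VQ}{\Theta},\quad\ve Q'=\frac{\xi VQ}{M}-F,
\end{equation}
where
\[
w=\frac{\Theta+\eta\Sigma V}{M},\qquad F=(1+\delta)\Theta+\Sigma w .
\]
Here $\Sigma$ and $Q$ represent the stress and the heat flux. With $m=1+\delta-\omega$ and $k=1-1/\alpha$, define
\begin{equation}\label{vars}
\begin{gathered}
d=\frac wV,\qquad s=\frac{\Sigma V}{\Theta},\qquad a=\frac{\xi w}{U},\qquad b=\frac{\xi Uw}{\Theta},\qquad q=\frac{Q'}{\Theta d},\qquad g=1+\eta s=\frac{Mw}{\Theta},\\
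h=\frac{a-\delta}{d},\qquad p=hb-ms,\qquad z=\frac{sd-b}{g}+1+\delta .
\end{gathered}
\end{equation}

\begin{lemma}\label{local}
Let $\omega\in I$, and let $\eta$ and $\ve|q_0|$ be small. Then \eqref{P} has a unique local solution such that $M,V,U/\xi,\Sigma,Q/\xi$ are analytic in $\xi^2$, $M(0)=1$ and, if $\ve>0$, $q(0)=q_0$. It depends continuously on $(\omega,q_0)$.

For $\ve=0$ the solution depends smoothly on $(\delta,\omega,\eta)$, including where these vanish. It is then unique among solutions for which $(M,V,U/\xi,\Sigma)$ differs from its value at $0$ by $O(\xi^2)$.
\end{lemma}
\begin{proof}
The initial values are determined by $s(0)=-(1+\delta)/n-\ve q_0$ and $w(0)=U'(0)=nV(0)=1+\eta s(0)$. We apply Lemma \ref{fuchs} in the variable $\xi^2$. For $\ve>0$ the unknown is $(M,V,U/\xi,\Sigma,Q/\xi)$ and the eigenvalues are $0,0,\frac12(\eta\Sigma(0)-n),-\frac12,-\frac12$. For $\ve=0$ we eliminate $Q$ and use $\xi M'=MF/\Theta$. Regard $F$ as a function of $(M,V,\Sigma)$. At $\eta=0$,
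\begin{equation}\label{FM}
F_M=1+\delta,\quad F_V=0\qquad\text{at}\quad(M,V,\Sigma)=(1,1/n,-1-\delta).
\end{equation}
The eigenvalues at $\eta=0$ are therefore $\frac12(1+\delta),-\frac n2,-\frac12,0$. All are less than $1$.
\end{proof}

\begin{lemma}\label{limit}
For $\eta=\ve=0$ the solution is global, $M,V,w>0$, and $z\equiv0$. As $\xi\to\infty$:
\begin{itemize}
\item if $\delta=\omega=0$, the limit of case {\rm(A)}, then $d\to0$, $h\equiv1$, $s\to1$ and $p=O(d)$;
\item in case {\rm(B)}, $d,h,s\to0$ uniformly for $\omega\in I$.
\end{itemize}
\end{lemma}
\begin{proof}
The solution is
\[
M''=M^{-k},\quad M(0)=1,\quad M'(0)=0,\quad U=M',\quad\Sigma=\xi U-(1+\delta)M,\quad V=\int_0^1t^{n-1}w(t\xi)\,dt .
\]
Thus $sd=\Sigma/M=b-1-\delta$, that is, $z=0$. If $\delta=\omega=0$, then $M=e^{U^2/2}$, $V=U/\xi$ and $a=d=b/U^2$, where
\[
b=Ue^{-U^2/2}\int_0^Ue^{t^2/2}dt=1+U^{-2}+O(U^{-4}).
\]
Hence $s=(b-1)/d=1+O(d)$ and $p=b-s=O(d)$.

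In case (B), $U^2=2\alpha(\Theta-1)$ and $U'=\Theta^{1-\alpha}$. Therefore $\Theta\thicksim\xi^{2\delta}$, $w\thicksim\xi^{\delta-1}$, $V\thicksim\xi^{-n}$ and $d\thicksim\xi^{-\omega}$. Differentiation gives $(\xi-\delta U/w)'=(1-\delta)/\Theta$, so $0<a-\delta\lesssim\xi^{-\delta}$. Also $sd=2\alpha(a-\delta)-2\alpha a/\Theta=O(\xi^{-\delta})$. Since $\omega\le\delta/2$, we get $h,s\to0$.
\end{proof}

Heat conduction is a singular perturbation of \eqref{P}. The next lemma handles it on bounded intervals.

\begin{lemma}\label{heat}
Fix a small $\eta$ and a compact set $I'\subset I$. Suppose that the solutions with $\ve=0$ and $\omega\in I'$ exist on $[0,\bar\xi]$ with $M,V,w>0$. Let $\Lambda$ be large enough, and consider solutions with $\ve>0$ and $\omega\in I'$ on intervals $[0,\xi_*]\subset[0,\bar\xi]$ on which $|q|\le\Lambda$.
\begin{enumerate}
\item[(i)] As $\ve\to0$, $(M,V,U/\xi,\Sigma,Q)$ converges to the solution with $\ve=0$, uniformly in $\xi,\xi_*,\omega,q_0$.
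\item[(ii)] If $\ve$ is small and $|q(\xi_*)|=\Lambda$, then $|q|>\Lambda$ immediately to the right of $\xi_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Differentiating the last equation of \eqref{P} gives
\begin{equation}\label{qeq}
\ve q'=\frac{\xi V}{M}(q+\mathcal R),\qquad\mathcal R=\frac{M}{\xi V}\Big(\frac{(\xi V/M)'Q-F'}{\Theta d}-\ve q\,(\ln\Theta d)'\Big).
\end{equation}
For (ii) it is enough to show $|\mathcal R|<\Lambda$. This includes $\xi_*=0$, where $\mathcal R$ extends continuously.

Let $\mathcal O$ be a small neighborhood of the point in \eqref{FM}, and let $o(1)$ denote quantities that are small with $\eta$ and $\mathcal O$. While $(M,V,\Sigma)\in\mathcal O$,
\[
|Q|\le(1+o(1))\Theta d\,\Lambda\xi,\qquad|\Sigma'|\le C\xi,\qquad|M'|+|V'|\le C\Lambda\xi .
\]
For $V'$ we used $V'=\int_0^1t^nw'(t\xi)dt$ and $w_V=O(\eta)$. So the solution stays in $\mathcal O$ for $\xi\le\xi_0(\Lambda)$. By \eqref{FM} and $M'=VQ/\Theta$,
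\[
|\mathcal R|\le(\delta+o(1))\Lambda+C+C\Lambda^2(\xi^2+\ve).
\]
As $\delta<1$, this is less than $\Lambda$ on $[0,\xi_0]$ if $\Lambda$ is large and $\xi_0,\ve$ are small. The same bounds, the Arzel\`a--Ascoli theorem and the uniqueness in Lemma \ref{local} give (i) on $[0,\xi_0]$.

For $\xi\ge\xi_0$ we have $Q=M(F+\ve q\Theta d)/(\xi V)$. Thus $(M,V,U,\Sigma)$ solves the regular system with $\ve=0$ up to an error $O(\ve\Lambda)$, and (i) follows from Gronwall's inequality. On this range $\mathcal R$ is a continuous function of $(\xi,M,V,U,\Sigma,Q,\ve q,\omega)$. By \eqref{qeq} it converges uniformly to $-q^0$, where $q^0$ belongs to the solution with $\ve=0$. Taking $\Lambda>\sup|q^0|$ proves (ii).
\end{proof}

\subsection{The a priori estimates}
A dot denotes the derivative in $L=\ln\xi$. By \eqref{P},
\[
f:=\dot M/M-1-\delta=d(s+\ve q).
\]
Put $\Gamma=\dot g/g=\eta\dot s/g$. The logarithmic derivatives of $V,U,\Theta,w$ are
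\begin{equation}\label{logs}
d-n,\qquad\delta+hd,\qquad2\delta+f/\alpha,\qquad\Gamma-1+\delta-kf,
\end{equation}
respectively. Together with $\Sigma'=Uhd$, they give
\begin{equation}\label{aut}
\begin{aligned}
\dot d&=d(\Gamma-\omega-d-kf),\qquad\dot b=b(\Gamma+hd-f),\qquad\dot s=p+s(d-f/\alpha),\\
\dot h&=\delta\Gamma/d+(\omega-\delta)h-\delta k(s+\ve q)+hd(1-h),\\
\dot z&=-fz+(1+\delta)\,d\,(\ve q+\eta s^2/g).
\end{aligned}
\end{equation}
Differentiating $Q=\Theta M(f+1+\delta)/(\xi V)$, we also find
\begin{equation}\label{fdot}
\dot f=\frac{ab}{g}\,q-(f+1+\delta)\Big[\Big(1+\frac1\alpha\Big)(f+1+\delta)-1+n-d\Big].
\end{equation}
We will keep the solution in the region
\begin{equation}\label{box}
|h|,|s|\le2,\qquad\tfrac12\le b\le3,\qquad0<d\le1,\qquad a\ge\delta/2,\qquad|z|\le\eta^{19/20}.
\end{equation}
Define $\hat p=\eta^{3/4}p/d$. Let $\mathsf m=\max\{|\hat p|,|q|/\Lambda\}$ if $\ve>0$, and $\mathsf m=|\hat p|$ if $\ve=0$.

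\begin{lemma}\label{trap}
One can choose $\omega_1$ and $\xi_1$ so that, for each small $\eta$, there are $\omega_\pm\in I$, $\Lambda$ and $\ve_0>0$ with the following properties for $0\le\ve\le\ve_0$, $\omega\in I$ and $|q_0|\le\Lambda$.
\begin{enumerate}
\item[(i)] The solution continues as long as $\mathsf m\le1$. For $\xi\ge\xi_1$ it satisfies \eqref{box} and $\dot d\le-\omega d/3$.
\item[(ii)] If there is a first point $\xi_e\ge0$ with $\mathsf m=1$, then $\mathsf m>1$ immediately to its right.
\item[(iii)] If $\omega=\omega_\pm$ and $\xi_e$ exists, then $\hat p(\xi_e)\ne\mp1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The proof has four steps. We always take $\ve_0\Lambda\le\eta$ and work where $\mathsf m\le1$.

\smallskip\noindent{\bf Step 1}. We first collect what is common to both cases. Given $\xi_1$, Lemmas \ref{local}--\ref{heat} show that on $[0,\xi_1]$ the solution is close to the one in Lemma \ref{limit}. On this interval $|\hat p|<1$ and (ii) holds, and $|z(\xi_1)|\le C(\xi_1)\eta$. By \eqref{logs}, the solution cannot cease to exist while \eqref{box} holds.

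In the region \eqref{box} we have, with absolute constants,
\begin{equation}\label{bd}
b=1+\delta+O(d+\eta^{19/20}),\qquad\Gamma=\eta p/g+O(\eta d)s,\qquad\dot d/d=-\omega+O(d+\eta|p|).
\end{equation}
We compute $\dot p=b\dot h+h\dot b-m\dot s$ from \eqref{aut}, using $hb=p+ms$ and the identity
\[
(\omega-\delta)m-\delta k(1+\delta)=(\omega-2\delta)(1-\omega).
\]
With $\zeta=\delta(1+\delta)\eta/d$, the result is
\begin{equation}\label{sp}
\begin{aligned}
\dot s&=p+O(d)s,\\
\dot p&=\cA p+\big[(\omega-2\delta)(1-\omega)+O(d+\delta\eta^{19/20})\big]s+O(\delta\ve|q|),\\
\cA&=\zeta-(1+2\delta-2\omega)+O\big(d+(1+\zeta)\eta^{19/20}\big).
\end{aligned}
\end{equation}
Moreover, \eqref{fdot} gives $\ve d\dot q=abq/g+O(1)$, and $ab/g\ge\delta/6$. If $\Lambda\ge C/\delta$, the level $|q|=\Lambda$ is therefore crossed strictly outwards. It remains to prove (i), (iii), and that $p\dot p>0$ when $|\hat p|=1$. The last property gives (ii) because $d$ decreases.

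\smallskip\noindent{\bf Step 2}. Consider case (A). Write $\omega=2\delta+\lambda\delta^{19/10}$, and let $\omega_\pm$ correspond to $\lambda=\pm1$. By \eqref{bd}, $h-s=p+O(d+\delta^{19/20})$. Hence
\begin{align}
\dot p&=\cA p+\lambda\delta^{19/10}s+O(d+\delta^{39/20}),\label{pA}\\
\dot h&=hd(1-h)+O\big((\zeta+\delta)|p|+\delta d+\delta^{19/10}\big).\label{hA}
\end{align}
Let $\nu$ be small. By Lemma \ref{limit} we can choose $\xi_1$ so that, for small $\delta$, we have $d\le\nu$, $|h-1|<\frac1{10}$ and $|p|\le Cd$ at $\xi_1$, with $C$ independent of $\nu$.

We argue by continuity, assuming \eqref{box}, $h,s\ge\frac12$ and $|p|+d\le\sqrt\nu$. Then $f\ge d/4$ and $\dot z=-fz+O(\eta d)$, so $|z|\le C(\xi_1)\eta$. Also $|\Gamma|\le\delta/2$, so
\begin{equation}\label{dA}
-3\delta-Cd\le\dot d/d\le-\delta .
\end{equation}

While $d\ge\delta^{9/5}$, we have $\zeta\lesssim\delta^{1/5}$. By \eqref{pA},
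\[
(p/d)^{\textstyle\cdot}=(\cA-\dot d/d)\,p/d+O(1),\qquad\cA-\dot d/d\le-\tfrac12 .
\]
Thus $|p|\le Cd$, with $C$ independent of $\nu$. Now \eqref{hA} reads $\dot h=d\,[h(1-h)+O(\delta^{1/10})]$. It follows that $|h-1|\le\frac1{10}$ and $|s-1|\le\frac15$.

Once $d\le\delta^{9/5}$, the assumption $|\hat p|\le1$ gives $|p|+|\dot s|\lesssim\delta^{-3/4}d$. By \eqref{dA}, the total further variation of $s$ is $O(\delta^{1/20})$, and $h-s$ stays small. All the assumed bounds are thus improved, which proves (i).

In the range $d\le\delta^{9/5}$ we have $\delta\le\dot\zeta/\zeta\le4\delta$ and
\[
\dot p=\cA p+O(\delta^{9/5}),\qquad\cA=\zeta-1+O\big((1+\zeta)\delta^{19/20}\big).
\]
Suppose $\zeta(L)\le1+\sqrt\delta$. At earlier points $L'$ of this range, $\cA\le2\sqrt\delta$, and $\cA\le-\sqrt\delta$ if $L-L'\ge4/\sqrt\delta$. Hence $\int_{L'}^L\cA\le12-\sqrt\delta(L-L')$. Duhamel's formula yields
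\begin{equation}\label{neutral}
|p|\lesssim\delta^{13/10}\quad\text{and}\quad|\hat p|\lesssim\delta^{1/20}\qquad\text{while }\zeta\le1+\sqrt\delta .
\end{equation}
So $|\hat p|=1$ requires $\zeta>1+\sqrt\delta$. In that case
\[
\cA|p|\ge\tfrac14\sqrt\delta\,\zeta\,\eta^{-3/4}d\ge c\delta^{7/4},
\]
which dominates $O(\delta^{9/5})$. Thus $p\dot p>0$.

For (iii), let $\lambda=1$. When $\zeta\ge\frac14$ we have $d\lesssim\delta^2$, and \eqref{pA} gives $\dot p\ge\cA p+\frac14\delta^{19/10}$. The interval on which $\frac14\le\zeta\le\frac12$ has length at least $1/(6\delta)$, and $\cA<0$ there. If $p\le0$ throughout this interval, $p$ would increase by at least $\delta^{9/10}/24$, contrary to \eqref{neutral}. So $p$ becomes positive, and it cannot return to zero. The case $\lambda=-1$ is symmetric.

\smallskip\noindent{\bf Step 3}. Consider case (B). For small $\nu$, choose $\xi_1$ so that $d,|h|,|s|\le\nu$ at $\xi_1$ for all small $\eta$. While \eqref{box} holds, \eqref{bd} gives $-2\omega\le\dot d/d\le-\omega/2$. Since $|\dot z|\le Cd(|z|+\eta)$, we get $|z|\le C(\xi_1)\eta$.

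While $\zeta\le\nu$, \eqref{sp} is a small perturbation of a constant system, with a forcing $O(\eta)$. The eigenvalues of that system are $\omega-2\delta$ and $\omega-1$, both at most $-3\omega$. Therefore
\[
|s|+|p|\le C\nu(\xi/\xi_1)^{-2\omega}+C\eta\le C(\xi_1)d .
\]
For $K\ge10$, the interval on which $\nu\le\zeta\le K$ has length bounded independently of $\eta$. Hence $|s|+|p|\le C(\xi_1,K)d$ and $|\hat p|<1$ as long as $\zeta\le K$.

For $\zeta\ge K$, we have $|\dot s|\le2\eta^{-3/4}d$, so
\[
|s|\le C(\xi_1,K)\eta+C\eta^{1/4}/K,\qquad|p|\le\eta^{1/4}.
\]
Thus $s,p,h$ remain small throughout, and (i) follows. If $|\hat p|=1$, then $\zeta>K$ and $\cA|p|\ge\frac12\zeta|p|\ge\frac12\delta\eta^{1/4}$. For large $K$ and small $\eta$ this dominates the other terms of $\dot p$, so $p\dot p>0$.

\smallskip\noindent{\bf Step 4}. It remains to find $\omega_\pm$ in case (B). First let $\ve=0$. By \eqref{aut}, the pair $(s,p)$ solves a homogeneous linear system, and $s(0)\ne0$. So we can write $(s,p)$ as a positive multiple of $(\sin\vartheta,\cos\vartheta)$, with $\vartheta$ continuous in $(\xi,\omega)$. At zeros of $s$ we have $\dot\vartheta=1$. Let $\xi_2(\omega)$ be the point where $\zeta=10$, which is continuous in $\omega$, and let $\mathsf N(\omega)$ be the number of zeros of $s$ in $(0,\xi_2]$.

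We claim that $\mathsf N(\omega_2)$ stays bounded as $\eta\to0$. There is at most one zero in $[0,\xi_1]$, because $\Sigma'=U(a-\delta)>0$ there. The interval on which $\nu\le\zeta\le10$ has bounded length and $\dot\vartheta$ is bounded on it. On the interval in between we have $d+\zeta\ge c\sqrt\eta$. By \eqref{sp}, the function $\psi=p/s+\frac12(1+2\delta-2\omega)$ satisfies there
\[
\dot\psi=-\psi^2+\tfrac14(1-2\delta)^2+O\big((d+\zeta)(1+|\psi|)\big).
\]
The derivative of $K_1(d-\zeta)$ is at most $-\frac12K_1\omega(d+\zeta)$. So this function is a strict subsolution if $K_1$ is large and $\nu$ is small. After a zero of $s$, $\psi$ starts from $+\infty$, and hence cannot reach $-\infty$. This interval therefore contains at most one zero. We conclude that $\mathsf N(\omega_2)\le N_2(\alpha)$ for small $\eta$. The bound does not involve $\omega_1$.

Next, the interval on which $|\zeta-1-2\delta|\le\sqrt\delta$ has length at least $c(\alpha)/\omega$. On it, as $\omega,\eta\to0$,
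\[
\dot\vartheta=\cos^2\vartheta-(\zeta-1-2\delta)\sin\vartheta\cos\vartheta+2\delta\sin^2\vartheta+o(1)\ge c(\alpha).
\]
We can thus fix $\omega_1$ so that $\mathsf N(\omega_1)\ge N_2+2$ for small $\eta$. Then the continuous function $\vartheta(\xi_2(\omega))$ takes two consecutive multiples of $\pi$ as values. This gives $\omega_\pm\in I$ such that $s=0$ and $\pm p>0$ at $\xi_2$.

For $\zeta\ge10$, \eqref{sp} gives $\pm\dot p\ge3|p|$ and $|\dot s|\le2|p|$ in the cone $\pm p\ge|s|$. The cone is invariant and $|p|$ increases in it, while $d$ decreases exponentially. So for $\omega=\omega_\pm$ the first exit occurs at a finite point, transversally, through $\hat p=\pm1$. Applying Lemma \ref{heat}(i) with $I'=\{\omega_\pm\}$ and $\bar\xi$ slightly beyond that point gives (iii) for small $\ve>0$ as well.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Let $0<\ve\le\ve_0$. For $(\lambda_1,\lambda_2)\in[-1,1]^2$ take
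\[
\omega=\tfrac{1+\lambda_1}2\,\omega_++\tfrac{1-\lambda_1}2\,\omega_-,\qquad q_0=\lambda_2\Lambda .
\]
Suppose that $\xi_e$ exists for all these parameters. By Lemma \ref{trap}(ii) it depends continuously on them. Then $(\lambda_1,\lambda_2)\mapsto-(\hat p,q/\Lambda)(\xi_e)$ maps the square continuously into its boundary, and by Brouwer's theorem it has a fixed point there. If $|\lambda_2|=1$ at this point, then $\xi_e=0$ and $\lambda_2=-\lambda_2$, which is absurd. If $|\lambda_1|=1$, Lemma \ref{trap}(iii) is violated. So some solution is global with $\mathsf m<1$. For $\ve=0$ the same argument applies with $\lambda_1$ alone. We extend this solution to $\xi<0$ by parity.

For this solution $\dot s$, $\dot b$ and $\dot d/d+\omega$ are $O(d)$, where constants may now depend on all parameters. Hence $s,b$ converge and $d\thicksim\xi^{-\omega}$. By \eqref{logs}, $\xi^nV$, $\xi^{-\delta}U$ and $\xi^{-2\delta}\Theta$ have positive finite limits.

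To bound their derivatives, let $Y=(\hat p,q)$, or $Y=\hat p$ if $\ve=0$. This function is bounded. By \eqref{aut} and \eqref{fdot}, the derivatives of $s,b,\ln d$ are smooth functions of $(d,s,b,Y)$, and
\[
d\,\dot Y=G(d,s,b,Y)
\]
with $G$ smooth up to $d=0$. At $d=0$ the matrix $G_Y$ is independent of $Y$ and triangular, with diagonal entries $\delta\eta b/g$ and, if $\ve>0$, $\delta b/(\ve g)$. Along the solution $G_Y$ therefore converges to a matrix with positive eigenvalues.

Assume that the $L$-derivatives of $Y$ of order less than $j$ are bounded. Differentiating the equation $j-1$ and $j$ times gives
\[
Y^{(j)}=O(1/d),\qquad d\,\dot Y^{(j)}=(G_Y+O(d))Y^{(j)}+O(1).
\]
In a suitable Euclidean norm and for large $L$, we get $d\,|Y^{(j)}|^{\textstyle\cdot}\ge c|Y^{(j)}|-C$. If $|Y^{(j)}|$ exceeded $2C/c$, it would grow at least like $\exp(\frac c2\int dL/d)$, contradicting the first bound. By induction all derivatives of $Y$ are bounded, and \eqref{logs} completes the proof. \qed

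\section{The proof of Theorem \ref{thm2}}
Let $\bar\ve=\ve$ if $\beta=\alpha$ and $\bar\ve=0$ if $\beta>\alpha$. Fix the profile of Theorem \ref{thm1} for $\bar\ve$. We set $T-t=e^{-\omega\tau}/\omega$ for $\tau\ge\tau_0$, where $T=e^{-\omega\tau_0}/\omega$ and $\tau_0$ is large. Constants in this section do not depend on $\tau_0$ or $\tau$.

We use the standard local theory (cf. \cite{LYZZ,TYZZ,ZZ}). Data satisfying \eqref{data} generate a unique local solution with $(v-1,u,\theta-1)$ continuous in every $H^N(\R)$. It depends continuously on the data, and it continues as long as its $H^3$ norm is bounded and $v,\theta$ stay away from zero. All our solutions are \emph{symmetric}: $v,\theta$ are even and $u,E$ are odd.

\subsection{Reformulation of the problem}
Define $y,r,\rho,\ell$ by
\[
\sinh y=e^\tau\sinh x,\qquad r=\frac{\partial x}{\partial y}=\frac{e^{-\tau}\cosh y}{\cosh x},\qquad\rho=\Big(\frac{e^{-\tau}}{r}\Big)^\omega,\qquad\ell=\frac{r_y}{r}=\tanh y-r\tanh x .
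\]
Then $r^2=\tanh^2x+e^{-2\tau}\sech^2x$, so $e^{-\tau}\le r\le1$ and $r$ has the size stated in \eqref{rates}. The derivative in $\tau$ at fixed $x$ is $\cD=\partial_\tau+\tanh y\,\partial_y$, and
\[
\cD\ln r=-\sech^2y,\qquad\cD\ln\rho=-\omega\tanh^2y .
\]
All $y$-derivatives of $\ell$ are bounded. Hence $|\partial_y^ir|\le C_ir$ and $|\partial_y^i\rho|\le C_i\rho$.

Write $v=r^{-n}e^A$, $u=r^\delta W$, $\theta=r^{2\delta}e^H$ and $X=(A,W,H)$. Put
\[
S=W_y+\delta\ell W,\qquad\Pi=\eta^{-1}e^{-A}(e^{\alpha H}S-e^H),\qquad\Psi=e^{(\beta+1)H-A}(H_y+2\delta\ell).
\]
With $\tilde\ve=\ve r^{2\delta(\beta-\alpha)}$ and $m'=2\delta(\beta+1)-1+n$, the system \eqref{sys} becomes
\begin{equation}\label{Xsys}
\begin{cases}
\cD A=-n\sech^2y+\rho e^{-A}S,\\
\cD W=\delta W\sech^2y+\rho(\Pi_y+m\ell\Pi)+k_1e^{-\omega\tau}r^{-\delta}E,\\
\cD H=2\delta\sech^2y+\rho e^{-H}\big(\alpha^{-1}\Pi S+\tilde\ve(\Psi_y+m'\ell\Psi)\big).
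\end{cases}
\end{equation}
We write this as $\cD X=\cF_\tau[X]+\mathcal E$, where $\mathcal E$ is the electric term. Since $\sech^2y\le\rho$, the components have the structure
\begin{equation}\label{struct}
\cF^l_\tau[X]=\rho\,G^l(X,W_y)+\rho\,\epsilon_l\big(b_l(X)X^l_{yy}+\tilde G^l(X,X_y)\big),\qquad(\epsilon_1,\epsilon_2,\epsilon_3)=(0,1,\tilde\ve).
\end{equation}
Here $b_l>0$. The smooth functions $G^l,\tilde G^l$ also depend on $(\tau,y)$, with bounded $y$-derivatives.

Let $\rho_\infty=\sech^\omega y$, and let $\cF_\infty$ be obtained on replacing $(\rho,\ell,\tilde\ve)$ by $(\rho_\infty,\tanh y,\bar\ve)$. This corresponds to the variables $\sinh y=\xi$ and $r=e^{-\tau}\cosh y$. By Theorem \ref{thm1}, the function
\[
\bar X(y)=\big(\ln(V\cosh^ny),\ U\cosh^{-\delta}y,\ \ln(\Theta\cosh^{-2\delta}y)\big)\big|_{\xi=\sinh y}
\]
solves $\cD\bar X=\cF_\infty[\bar X]$ and is bounded together with all its derivatives.

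Let $\lambda_0=\omega$ if $\beta=\alpha$, and $\lambda_0=\min\{\omega,2\delta(\beta-\alpha)\}$ otherwise. The functions $1-\rho_\infty/\rho=1-\sech^\omega x$, $\ell-\tanh y$ and $\tilde\ve-\bar\ve$ are $O(r^{\lambda_0})$ with all their $y$-derivatives. Since $\rho r^{\lambda_0}\le e^{-\lambda_0\tau}$,
\begin{equation}\label{coef}
\text{the coefficients of $\cF_\tau-\cF_\infty$ and their $y$-derivatives are }O(e^{-\lambda_0\tau}).
\end{equation}
Also $\rho_\infty\le\rho\le\rho_\infty+e^{-\omega\tau}$.

We now glue the profile to the equilibrium. Fix a small $x_0\in(0,1)$ and even smooth functions $\varphi_0,\varphi_1$ with values in $[0,1]$. The first is supported in $|x|\le x_0$ and equals $1$ for $|x|\le x_0/2$. The second is supported in $1\le|x|\le3$ and has integral $1$. For $|a_0|\le\frac12$ set
\[
X_*=\varphi_0(x)\bar X(y)+(1-\varphi_0(x))\big(n\ln r+\ln(1-a_0\varphi_1(x)),\ 0,\ -2\delta\ln r\big).
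\]
This function is bounded with all its $y$-derivatives, and it represents the state $(1,0,1)$ for $|x|\ge3$. Constants may depend on $x_0$, but not on $a_0$. The perturbation $Z=X-X_*$ solves
\begin{equation}\label{Zeq}
\cD Z=\cF_\tau[X_*+Z]-\cF_\tau[X_*]+\mathcal G,\qquad\mathcal G=\cF_\tau[X_*]-\cD X_*+\mathcal E .
\end{equation}
We write $Z_i=\partial_y^iZ$ and $\|Z\|_{N,\tau}^2=\sum_{i\le N}\|\rho Z_i\|^2$, with integrals taken in $y$. The norm $\|\cdot\|_{N,\infty}$ is defined in the same way with $\rho_\infty$. Sobolev's inequality gives $\rho|Z_i|\le C\|Z\|_{i+1,\tau}$.

\subsection{The a priori estimates}
For a large integer $N\ge10$ we assume
\begin{equation}\label{apriori}
\|Z\|_{C^{N-3}}\le1,\qquad\|Z\|_{N,\tau}\le1 ,
\end{equation}
and that the data satisfy \eqref{data} and equal $(1,0,1)$ for $|x|\ge3$.

\begin{lemma}\label{force}
Under these assumptions, $\|\mathcal G\|_{N,\tau}+\|\mathcal G\|_{C^{N-3}}\le Ce^{-\lambda_0\tau}$.
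\end{lemma}
\begin{proof}
The function $\cF_\tau[X_*]-\cD X_*$ is supported in $|x|\le3$, where $\rho\lesssim\rho_\infty\in L^2$. It is $O(e^{-\lambda_0\tau})$ with all derivatives. For $|x|\le x_0/2$ this is \eqref{coef}. For $|x|\ge x_0/2$ both terms are $O(\rho)=O(e^{-\omega\tau})$.

For $\mathcal E$, note that \eqref{apriori} gives $c\le v\le C(1+|x|^{-n})$, $|u|\le C$ and $\|(v-1,u)\|_{L^2(|x|\ge3)}\le Ce^{\omega\tau}$. We claim that
\begin{equation}\label{Ebound}
\|(E,\chi\Phi)\|_{L^\infty}\le C,\qquad\|(E,\chi\Phi)\|_{L^2(dx)}\le Ce^{\omega\tau}.
\end{equation}
When $\chi=0$, the initial field is bounded and supported in $|x|\le3$, and $E_t=-k_2u$. This gives \eqref{Ebound}.

When $\chi=1$, in the Eulerian variable $\mathsf x=\int_0^xv$ we have $\Phi''=k_2(v^{-1}-e^{-\Phi})$ and $E=\Phi'$. The maximum principle gives $\Phi\ge-C$, so $|\Phi''|\le C$. Moreover $v^{-1}\ge c$ outside an interval of bounded length. If $\Phi$ had a very large maximum at $\mathsf x_0$, it would remain very large on $[\mathsf x_0,\mathsf x_0+C]$, and integrating twice would give $\Phi(\mathsf x_0+C)>\Phi(\mathsf x_0)$. So $\Phi$ is bounded, and hence so is $E$. The $L^2$ bound follows from
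\[
\int_\R v\big(E^2+k_2\Phi(1-e^{-\Phi})\big)dx=k_2\int_\R(v-1)\Phi\,dx\le C+Ce^{\omega\tau}\|\Phi\|_{L^2(dx)} .
\]

Since $E$ is odd, $|E|\lesssim|x|^{1-n}\lesssim r^{\delta+\omega}$ for $|x|\le3$. Furthermore,
\[
E_y=k_2\big(r-r^{\delta+\omega}e^{A-\chi\Phi}\big),\qquad\Phi_y=r^{\delta+\omega}e^AE .
\]
For $i\le N$ it follows that $|\partial_y^i(r^{-\delta}E)|\le C(1+\sum_{j<i}|Z_j|)$. For $|x|\ge3$, where $\ln v$ is the first component of $Z$, the term $1$ can be replaced by $|E|+\chi|\Phi|$. There $\rho\thicksim e^{-\omega\tau}$, so \eqref{Ebound} bounds $r^{-\delta}E$ in both norms of the lemma.
\end{proof}

Let $\cL=-\tanh y\,\partial_y+\cF_\infty'[\bar X]$ be the operator linearized at the profile.

\begin{lemma}\label{energy}
For every sufficiently large $N$ there is $C_1$ such that, for large $\tau_0$ and under \eqref{apriori}, the energy $\mathsf E=\|\rho Z_N\|^2+C_1\|\rho Z\|^2\thicksim\|Z\|_{N,\tau}^2$ satisfies
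\begin{equation}\label{en}
\frac{d\mathsf E}{d\tau}+\frac\omega2\mathsf E\le C\|\rho^2Z\|^2+C\|\mathcal G\|^2_{N,\tau}.
\end{equation}
The same estimate, with $\rho_\infty$ in place of $\rho$ and $\mathcal G=0$, holds for smooth solutions of $Z_\tau=\cL Z$.
\end{lemma}
\begin{proof}
In this proof $C$ and $O(\cdot)$ are independent of $N$ unless they carry a subscript. If \eqref{struct} is differentiated at most $N$ times, each product contains at most one derivative of $X$ of order above $N-3$. Hence
\begin{equation}\label{tame}
\big|\partial_y^i(\cF_\tau[X]-\cF_\tau[X_*])\big|\le C_N\rho\sum_{j\le i+2}|Z_j|\qquad(i\le N).
\end{equation}
Keeping track of the top order terms, we find
\begin{align*}
(\cD+N\sech^2y)Z_N^l={}&\rho\,O(|Z_N|+|Z^2_{N+1}|)+\rho\,O_N(|Z_N^2|)+O_N\Big(\sum_{i<N}|Z_i|\Big)+\partial_y^N\mathcal G^l\\
&+\rho\,\epsilon_l\Big(b_lZ^l_{N+2}+c_l\cdot Z_{N+1}+O_N(|Z^l_{N+1}|+|Z_N|)\Big).
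\end{align*}
Superscripts on $Z$ denote components. The vector $c_l=\partial_{X_y}\tilde G^l$ is bounded in $C^1$ independently of $N$.

Multiply by $\rho^2Z_N^l$, sum over $l$, and integrate by parts in the terms with $b_l$ and $c_l$. Young's inequality gives
\begin{align*}
&\frac12\frac{d}{d\tau}\|\rho Z_N\|^2+\int\Big((N-\tfrac12)\sech^2y+\omega\tanh^2y-C\rho\Big)\rho^2|Z_N|^2+c\sum_l\int\rho^3\epsilon_l|Z^l_{N+1}|^2\\
&\qquad\le C_N\sum_l\int\rho^3\epsilon_l|Z_N^l|^2+C_N\big(\|Z\|_{N-1,\tau}+\|\mathcal G\|_{N,\tau}\big)\|\rho Z_N\| .
\end{align*}
Recall that $\rho\le\rho_\infty+e^{-\omega\tau}$ and that $\rho_\infty$ vanishes at infinity. So the bracket on the left is at least $3\omega/4$ when $N$ and $\tau_0$ are large.

For a weight $\mathsf w$ with $|\mathsf w_y|\lesssim\mathsf w$ and any $\nu>0$, integration by parts gives
\[
\int\mathsf w\phi_y^2\le\nu\int\mathsf w\phi_{yy}^2+C(\nu)\int\mathsf w\phi^2 .
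\]
With $\mathsf w=\rho^3\epsilon_l$, this absorbs the first sum on the right, at the cost of $C_N\|Z\|^2_{N-1,\tau}$. With $\mathsf w=\rho^2$, it gives $\|Z\|_{N-1,\tau}\le\nu\|\rho Z_N\|+C_N(\nu)\|\rho Z\|$. Therefore
\[
\frac{d}{d\tau}\|\rho Z_N\|^2+\omega\|\rho Z_N\|^2\le C_N\|\rho Z\|^2+C_N\|\mathcal G\|_{N,\tau}^2 .
\]
Multiplying \eqref{Zeq} by $\rho^2Z$ and using \eqref{tame} with $i=0$, we also get
\[
\frac{d}{d\tau}\|\rho Z\|^2+\omega\|\rho Z\|^2\le C_N\|\rho^2Z\|\,\|Z\|_{2,\tau}+C\|\mathcal G\|_{0,\tau}^2 .
\]
Adding a large multiple of this inequality to the previous one proves \eqref{en}. The linear equation has the same structure, so the same computation applies to it.
\end{proof}

Fix $N$ so that Lemma \ref{energy} applies at all orders at least $N-2$. Let $\mathcal H$ be the Hilbert space of symmetric functions with $\|Z\|_{N-2,\infty}<\infty$.

\begin{lemma}\label{split}
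The equation $Z_\tau=\cL Z$ defines a strongly continuous semigroup on $\mathcal H$. There are numbers $\lambda_-<\lambda<\lambda_+$ with $0<\lambda<\lambda_0/8$, a finite rank projection $\mathbb P$ commuting with the semigroup, and an inner product on its range, such that
\[
\|e^{\tau\cL}(1-\mathbb P)\|_{\mathcal H\to\mathcal H}\le Ce^{-\lambda_+\tau},\qquad\langle\cL Y,Y\rangle\ge-\lambda_-|Y|^2\quad(Y\in\operatorname{Ran}\mathbb P).
\]
\end{lemma}
\begin{proof}
Adding $\nu\partial_y^2$ to $\cL$ gives a uniformly parabolic system whose coefficients, after conjugation by $\rho_\infty$, are bounded with all derivatives. The energy estimates hold for it at all large orders, with an extra term $C\nu\mathsf E$. Letting $\nu\to0$ solves the equation for data in $C_c^\infty$. Uniqueness and the extension to $\mathcal H$ follow from \eqref{en}.

Equip $\mathcal H$ with the norm $\mathsf E^{1/2}$ of order $N-2$. By \eqref{en},
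\[
\|e^{\cL}Z\|_{\mathcal H}^2\le e^{-\omega/2}\|Z\|^2_{\mathcal H}+C\int_0^1\|\rho_\infty^2e^{\tau\cL}Z\|^2d\tau .
\]
Multiplication by $\rho_\infty^2$ is compact from $\mathcal H$ to $L^2$, so the integral tends to zero along weakly null sequences. Hence the essential norm of $e^{\cL}$ is at most $e^{-\omega/4}$. Outside the disc of this radius, the spectrum consists of isolated eigenvalues of finite multiplicity. Choose $\lambda\in(0,\lambda_0/8)$ such that none has modulus $e^{-\lambda}$, and let $\mathbb P$ be the Riesz projection onto those of larger modulus. The first estimate follows from the spectral radius formula. The second holds in a suitable inner product, since the eigenvalues of $\cL$ on $\operatorname{Ran}\mathbb P$ have real part greater than $-\lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
\noindent{\bf Step 1}. We choose a family of data. Symmetric $C_c^\infty$ functions are dense in $\mathcal H$. So there is a linear map $\iota$ from $\operatorname{Ran}\mathbb P$ into such functions with $\mathbb P\iota Y=Y$. Take
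\[
Z(\tau_0)=\iota Y,\qquad|Y|\le e^{-\lambda\tau_0}.
\]
For large $\tau_0$ this function is small and supported in $|x|\le x_0/2$. On $|x|\le x_0$ we then have $c\le v_0\le C|x|^{-n}$, $c|x|^{2\delta}\le\theta_0\le C$ and $|u_0|\le C$, with constants independent of $x_0$. Put
\[
a_0=\int_{|x|\le x_0}(v_0-1)\,dx=O(x_0^{1-n}),
\]
which depends continuously on $Y$. Then \eqref{data} holds, and the integral in \eqref{small} is $O(x_0^{1-n})$. We fix $x_0$, before $N$ and $\tau_0$, so that $|a_0|\le\frac12$ and \eqref{small} holds.

\smallskip\noindent{\bf Step 2}. Consider the solution as long as
\begin{equation}\label{boot}
\|Z\|_{C^{N-3}}\le1,\qquad\|Z\|_{N,\tau}\le e^{-3\lambda\tau/4},\qquad|\mathbb PZ|\le e^{-\lambda\tau}.
\end{equation}
By the local theory it cannot break down at a finite $\tau$ while these bounds hold. Write \eqref{Zeq} as $Z_\tau=\cL Z+\mathcal N$, where
\[
\mathcal N=\big(\cF_\tau[X_*+Z]-\cF_\tau[X_*]-\cF_\tau'[X_*]Z\big)+\big(\cF'_\tau[X_*]-\cF'_\infty[\bar X]\big)Z+\mathcal G .
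\]
The derivatives of order at most $N-2$ of the first term are bounded by
\[
C\rho\sum_{i\le N-3}|Z_i|\sum_{j\le N}|Z_j|\le C\|Z\|_{N,\tau}\sum_{j\le N}|Z_j| .
\]
The second term involves a second order operator whose coefficients are $O(e^{-\lambda_0\tau})$ with all derivatives. This follows from \eqref{coef} for $|x|\le x_0/2$, and from $\rho\lesssim e^{-\omega\tau}$ elsewhere. Together with Lemma \ref{force}, we obtain
\begin{equation}\label{Nest}
\|\mathcal N\|_{\mathcal H}\le C\|Z\|_{N,\tau}^2+Ce^{-\lambda_0\tau}\le Ce^{-3\lambda\tau/2}.
\end{equation}
Duhamel's formula and Lemma \ref{split} give $\|(1-\mathbb P)Z\|_{\mathcal H}\le Ce^{-\lambda\tau}$. With the third bound in \eqref{boot},
\[
\|\rho^2Z\|\le\|\rho_\infty Z\|+e^{-\omega\tau}\|\rho Z\|\le Ce^{-\lambda\tau}.
\]
Since $2\lambda<\omega/2$, Lemma \ref{energy} now yields $\|Z\|_{N,\tau}\le Ce^{-\lambda\tau}$.

For $i\le N-3$, \eqref{tame}, Lemma \ref{force} and Sobolev's inequality then give
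\[
|(\cD+i\sech^2y)Z_i|\le Ce^{-\lambda\tau}+C\sech^2y\sum_{1\le j<i}|Z_j| .
\]
Integrating at fixed $x$ and using induction on $i$, we find $\|Z\|_{C^{N-3}}\le Ce^{-\lambda\tau_0}$. For large $\tau_0$ the first two bounds in \eqref{boot} are thus strictly improved.

\smallskip\noindent{\bf Step 3}. Only the third bound in \eqref{boot} can fail. Where it is an equality, Lemma \ref{split} and \eqref{Nest} give
\[
\frac{d}{d\tau}\big(e^{2\lambda\tau}|\mathbb PZ|^2\big)\ge2(\lambda-\lambda_-)-Ce^{-\lambda\tau/2}>0 .
\]
Suppose that equality is reached for every $Y$, first at the time $\tau_e(Y)$. Then $\tau_e$ is continuous, and it equals $\tau_0$ when $|Y|=e^{-\lambda\tau_0}$. The map $Y\mapsto e^{\lambda(\tau_e-\tau_0)}\mathbb PZ(\tau_e)$ would retract a finite-dimensional ball onto its boundary, which is impossible. Hence for some $Y$ the bounds \eqref{boot} hold for all $\tau\ge\tau_0$. (If $\mathbb P=0$, take $Y=0$.)

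The corresponding solution is smooth on $[0,T)\times\R$, and $X=(A,W,H)$ is bounded there. Since $v=r^{-n}e^A$, $u=r^\delta W$ and $\theta=r^{2\delta}e^H$, this is \eqref{rates}. \qed

\section{Appendix}
We include the classical Briot--Bouquet type statement used in Lemma \ref{local}.

\begin{lemma}\label{fuchs}
Let $G(t,Y)$ be analytic near $(0,Y_0)$ with $G(0,Y_0)=0$. Suppose that all eigenvalues of $\mathbb A=G_Y(0,Y_0)$ have real part less than $1$. Then $tY_t=G(t,Y)$ has exactly one local solution with $Y=Y_0+O(t)$ as $t\to0^+$. It is analytic in $t$, and in any parameters on which $G$ and $Y_0$ depend analytically.
\end{lemma}
\begin{proof}
Setting $Y=Y_0+t\tilde Y$ gives $t\tilde Y_t+(1-\mathbb A)\tilde Y=G_t(0,Y_0)+tG_1(t,\tilde Y)$ with $G_1$ analytic. For bounded $\tilde Y$ this is equivalent to
\[
\tilde Y(t)=\int_0^1s^{-\mathbb A}\big[G_t(0,Y_0)+st\,G_1(st,\tilde Y(st))\big]ds .
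\]
The matrix $s^{-\mathbb A}$ is integrable on $(0,1)$. For small $|t|$ the right side is therefore a contraction on a large ball, both of bounded continuous functions and of bounded holomorphic functions of $t$ and the parameters.
\end{proof}

\end{document}
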